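\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\ply}{{\rm ply}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the Complexity of \\Minor Containment in Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A digraph $H$ is a {\em butterfly minor} of a digraph $G$ if it arises from a subgraph of $G$ by repeatedly contracting an edge that is the only edge leaving its tail or the only edge entering its head. We prove two hardness results for this relation.
(1) The two disjoint paths problem is NP-complete on digraphs that exclude a fixed butterfly minor, which may be taken to be a bidirected tree.
(2) For every fixed $t \geq 294$, it is NP-hard to distinguish digraphs containing a subdivision of the complete digraph $K_t$ from digraphs with no $K_{294}$ butterfly minor. The latter digraphs may also be required to exclude a fixed bidirected tree.
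Both results persist if strongly connected subgraphs may be contracted as well.

Hence testing for a fixed butterfly minor can be NP-complete, and the minor test of Robertson and Seymour has no directed counterpart unless P $=$ NP. Under the same assumption, we refute Seymour's conjecture that topological containment is polynomial for every fixed planar digraph without big vertices. Unless NP $=$ coNP, digraphs excluding a complete butterfly minor admit no approximate characterization with efficiently checkable certificates.
\end{abstract}

\section{Introduction}
An edge $(u, v)$ of a digraph is {\em butterfly contractible} if it is the only edge leaving $u$ or the only edge entering $v$. A digraph $H$ is a {\em butterfly minor} of a digraph $G$ if it can be obtained from $G$ by deleting vertices and edges and contracting butterfly contractible edges \cite{JRST01}. It is a {\em strong minor} of $G$ if it can be obtained by deletions and by contractions of strongly connected subgraphs \cite{KS15}. We say simply {\em minor} when both kinds of contraction are allowed, in any order. Finally, $H$ is a {\em topological minor} of $G$ if a subgraph of $G$ is a subdivision of $H$. Every topological minor is a butterfly minor.

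The main algorithmic outcome of the Graph Minors project is that, in undirected graphs, the $k$ disjoint paths problem for fixed $k$ and the test for a fixed minor can be solved in polynomial time \cite{RS95}. In digraphs, Fortune, Hopcroft, and Wyllie \cite{FHW80} showed that already the two disjoint paths problem is NP-complete. Much work has therefore gone into finding the part of the undirected theory that does carry over. One approach restricts the input. For fixed $k$, the $k$ disjoint paths problem is polynomial on acyclic \cite{FHW80}, planar \cite{Sch94}, and semicomplete \cite{CSS15} digraphs. On semicomplete digraphs one can also test for a fixed topological, butterfly, or strong minor in polynomial time \cite{FS13,FP19}. Kitsunai, Kobayashi, and Tamaki \cite{KKT15}, in search of wider classes with such algorithms, extended the test for topological minors to {\em $h$-semicomplete} digraphs, in which each vertex is non-adjacent to at most $h$ others.

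On unrestricted inputs, topological containment is NP-complete for many fixed digraphs $H$, as shown by Bang-Jensen, Havet, and Maia \cite{BHM15}. Their reductions depend on degrees. A vertex is {\em big} if its in-degree or out-degree is at least 3, or if the sum of the two is at least 4. An instance of the two disjoint paths problem can be made free of big vertices, and then it cannot host the big vertices of $H$. Seymour conjectured that topological containment is polynomial whenever $H$ is planar and has no big vertices (see \cite{BHM15,HMM18}).

Degrees are of no help for butterfly minors, and the known results point towards algorithms. Suppose $H$ is a butterfly minor of a cylindrical grid. Then the digraphs without $H$ as a butterfly minor have bounded directed treewidth, by the directed grid theorem of Kawarabayashi and Kreutzer \cite{KK15}. So the $k$ disjoint paths problem is polynomial on them \cite{JRST01}, and $H$ can be tested for in polynomial time (see \cite{AKKW16}). Further steps of the Graph Minors project, including flat wall theorems \cite{GKKK20,HKKW26} and a tangle tree-decomposition \cite{GKKK22}, have since been carried out for digraphs. However, not every planar digraph is a butterfly minor of a cylindrical grid, and Giannopoulou and Wiederrecht \cite{GW21} point out that a structural description is lacking even when a planar digraph is excluded. To our knowledge, it has remained open whether every fixed butterfly minor can be tested for in polynomial time, and whether excluding a butterfly minor makes the two disjoint paths problem polynomial.

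We answer both questions in the negative, assuming P $\neq$ NP. Let $K_t$ be the digraph on $t$ vertices with all $t(t-1)$ edges. Let $T_d$ be the complete ternary tree of height $d$, which has $3^d$ leaves, with each edge replaced by two opposite edges.

\begin{theorem}
\label{thm:paths}
The two disjoint paths problem is NP-complete on digraphs that have neither $K_{98}$ nor $T_{25}$ as a minor.
\end{theorem}

\begin{theorem}
\label{thm:gap}
Given a CNF formula $\varphi$ and an integer $t \geq 2$, one can construct, in time polynomial in $|\varphi|$ and $t$, a digraph $D$ with the following properties.
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $K_t$ is a topological minor, a butterfly minor, and a strong minor of $D$.
\item If $\varphi$ is unsatisfiable, then neither $K_{294}$ nor $T_{26}$ is a minor of $D$.
\end{enumerate}
\end{theorem}

Each of our containment problems is in NP, with the subdivision or the sequence of operations as a certificate. Taking $t = |V(H)|$ in Theorem~\ref{thm:gap} therefore gives the next theorem.

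\begin{theorem}
\label{thm:npc}
Let $H$ be a fixed digraph that has $K_{294}$ or $T_{26}$ as a minor. Then it is NP-complete to decide if a given digraph has $H$ as a butterfly minor. The same holds for topological minors, strong minors, and minors.
\end{theorem}

The hypothesis holds for almost all digraphs $H$. It holds for every bidirected graph of sufficiently large pathwidth, since graphs excluding a fixed tree as a minor have bounded pathwidth \cite{RS83}. It also holds for every $h$-semicomplete digraph whose directed pathwidth is large enough in terms of $h$. Indeed, such a digraph has a semicomplete subgraph of large pathwidth \cite[Theorem~2]{KKT15}, and hence contains a subdivision of $K_{294}$ \cite{FS13}.

\begin{corollary}
There is a strongly connected planar digraph $H$ without big vertices for which topological containment is NP-complete. Thus Seymour's conjecture is false unless P $=$ NP.
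\end{corollary}
\begin{proof}
Take a plane drawing of $T_{26}$. Replace each vertex by a small directed cycle around it, with one new vertex for each incident edge. The resulting digraph $H$ is planar and strongly connected. Each of its vertices is incident with two edges of its cycle and one other edge, so it is not big. Contracting the cycles gives $T_{26}$, and Theorem~\ref{thm:npc} applies.
\qed
\end{proof}

Theorem~\ref{thm:gap} also limits the form of a directed structure theorem. The undirected structure theorem \cite{RS03} provides a decomposition of every graph that excludes a fixed minor. The decomposition can be checked in polynomial time, and it certifies the absence of some larger complete minor. Unless NP $=$ coNP, no theorem of this form holds for butterfly minors.

\begin{corollary}
Let $H$ be $K_{294}$ or $T_{26}$. Let ${\cal S}$ be a class of digraphs that contains every digraph without $H$ as a butterfly minor, and suppose that, for some $t$, no member of ${\cal S}$ has $K_t$ as a butterfly minor. Then membership in ${\cal S}$ is coNP-hard.
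\end{corollary}
\begin{proof}
The digraph $D$ of Theorem~\ref{thm:gap} is in ${\cal S}$ if and only if $\varphi$ is unsatisfiable.
\qed
\end{proof}

This leaves room for structure theorems whose conditions are themselves hard to check, such as the absence of two crossing paths. We have not optimized the constants, and we do not obtain a classification of all digraphs $H$. In particular, our method says nothing about acyclic $H$.

\subsubsection{Techniques}
In the reduction of \cite{FHW80}, the wiring between the gadgets follows the formula and can contain arbitrary minors. We replace this wiring by a planar grid whose edges run from left to right. Everything non-planar is confined to a narrow {\em seam}, which joins the right side of the grid back to its left side. The seam forces the two paths to wind around the resulting cylinder as interleaved spirals, one ascending and one descending. These fill the grid so tightly that a detour taken by one turn displaces the next turn. A truth value can thus be sent between distant places on the seam.

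The displacements transmit implications only, and we recover a consistent assignment by repeating the formula, a device of Lokshtanov, Marx, and Saurabh \cite{LMS18}. Local constraints in the seam are enforced by the switch of \cite{FHW80}. The overall shape is suggested by a phenomenon known from the directed flat wall theorems \cite{GKKK20,HKKW26}: adding a row of crosses to a cylindrical grid need not create a large complete butterfly minor.

To exclude minors, we use only the inclusions and disjointness among strongly connected subgraphs. A {\em strong set} of a digraph is a set of at least two vertices that induces a strongly connected subgraph. A strong set that reaches both sides of a level of the seam, while avoiding the few vertices guarding that level, must pass the level inside the grid, once upwards and once downwards. By planarity, two disjoint strong sets cannot both do so. This bounds a pathwidth-like parameter that is monotone under minors, and Theorem~\ref{thm:paths} follows.

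For Theorem~\ref{thm:gap}, we draw a complete digraph and replace every crossing by a copy of the hard instance. Guruswami et al.~\cite{GKRSY03} used such a replacement to show that edge-disjoint paths are hard to approximate. We make the drawing on a cylinder, with all crossed edges winding in the same direction, which allows us to exclude even a tree. Borrowing a term from the theory of interval graphs \cite{LB62}, we call three pairwise disjoint strong sets an {\em asteroidal triple} if every two of them lie in a common strong set that is disjoint from the third. The following theorem does not depend on our particular hard instances.

\begin{theorem}
\label{thm:cylinder}
Given an instance $G$ of the two disjoint paths problem and an integer $k \geq 2$, one can construct in time polynomial in $|V(G)|$ and $k$ a digraph $D$, containing vertices $v_1, \ldots, v_k$ and disjoint induced copies of $G$, with the following properties.
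\begin{enumerate}
\item If $G$ is a yes-instance, then $D$ contains a subdivision of the complete digraph on $v_1, \ldots, v_k$ in which the edges $(v_i, v_{i+1})$ are not subdivided.
\item If $G$ is a no-instance, then every asteroidal triple of $D$ has a member contained in one of the copies of $G$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:reduction} constructs the hard instances. Section~\ref{sec:ply} bounds their minors and derives Theorems~\ref{thm:paths} and~\ref{thm:gap}, the latter from Theorem~\ref{thm:cylinder}. Section~\ref{sec:cylinder} contains the proof of Theorem~\ref{thm:cylinder}.

\section{Notation}
\label{sec:prelim}
We write $[n]$ for $\{1, \ldots, n\}$. Digraphs are finite and have no loops or parallel edges, except for the auxiliary digraph $G_0$ in Section~\ref{sec:reduction}. Two opposite edges are allowed. Loops and duplicate edges created by a contraction are discarded. The subgraph of $G$ induced by $S \subseteq V(G)$ is $G[S]$. Paths, cycles, and walks are directed, and {\em disjoint} means vertex-disjoint.

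An instance of the {\em two disjoint paths problem} is a digraph with four distinct {\em terminals} $s_1, t_1, s_2, t_2$. It is a yes-instance if there are disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$. We always assume that no edge enters $s_1$ or $s_2$ and no edge leaves $t_1$ or $t_2$, since the paths cannot use such edges.

\section{Reduction}
\label{sec:reduction}
Let $\varphi$ be a CNF formula with variables $x_1, \ldots, x_n$ and clauses $C_1, \ldots, C_m$, where $n, m \geq 1$. We may assume that no clause is empty and that no variable occurs twice in a clause. This section builds an instance $G_\varphi$ of the two disjoint paths problem that is a yes-instance exactly when $\varphi$ is satisfiable.

Let $M = (n+1)m$ and $N = nM$. Note that $N$ is even. Extend the list of clauses periodically to $C_1, \ldots, C_M$, so that it consists of $n + 1$ consecutive {\em copies} of $\varphi$. For each positive integer $i$, let $x(i)$ be the variable whose subscript is congruent to $i$ modulo $n$. An index $i \in [N]$ stands for the pair of the variable $x(i)$ and the clause $C_{\lceil i/n \rceil}$.

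We begin with the {\em grid} $R$. It is the union, over all $i \in [N]$ and all integers $z$ with $i \leq z \leq i + n$, of the two paths
\[
u_{i,z} \to w_{i,z} \to u_{i,z+1}
\qquad\mbox{and}\qquad
u_{i,z} \to w_{i-1,z} \to u_{i,z+1}.
\]
We call them the {\em upper route} and the {\em lower route} of {\em track} $i$ in {\em column} $z$. In a column common to tracks $i$ and $i+1$, the upper route of track $i$ and the lower route of track $i+1$ share their middle vertex. For $i \in [N]$, we set
\[
a_i = u_{i,i}, \qquad a'_i = w_{i,i}, \qquad
b'_i = w_{i-1,i+n}, \qquad b_i = u_{i,i+n+1},
\]
and we name the edges
\[
\alpha_i = (a_i, a'_i), \qquad \beta_i = (b'_i, b_i).
\]
Thus $\alpha_i$ lies on the upper route in the first column of track $i$, and $\beta_i$ lies on the lower route in its last column. The vertices $a_i, a'_i$ are {\em entries} and the vertices $b_i, b'_i$ are {\em exits}. In $R$, no edge enters $a_i$ and only $\alpha_i$ enters $a'_i$. Likewise, no edge leaves $b_i$ and only $\beta_i$ leaves $b'_i$.

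Draw $u_{i,z}$ at the point $(z, i)$, draw $w_{i,z}$ at $(z + \frac12, i + \frac12)$, and draw the edges as straight segments. No two edges cross. Every edge goes from left to right, so $R$ is acyclic. A {\em traverse} is a path of $R$ from an entry to an exit. We extend the drawing of a traverse $Q$ by a horizontal ray to the left from its first vertex and a horizontal ray to the right from its last vertex. The result is the graph of a continuous function $h_Q: \mathbb{R} \to \mathbb{R}$.

\begin{proposition}
\label{prop:order}
If $Q$ and $Q'$ are disjoint traverses, then either $h_Q < h_{Q'}$ everywhere or $h_Q > h_{Q'}$ everywhere.
\end{proposition}
\begin{proof}
Every point of the drawing whose height is a multiple of $\frac12$ is a vertex. Each entry is the leftmost vertex at its height, and each exit is the rightmost vertex at its height. Hence each added ray meets the drawing only in its origin, and rays with different origins are disjoint. So the graphs of $h_Q$ and $h_{Q'}$ are disjoint, and the claim follows by continuity.
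\qed
\end{proof}

Let $R^+$ be obtained from $R$ by adding one {\em return edge} for each $i \in [N-2]$, namely $(b_i, a_{i+2})$ if $i$ is odd and $(b_{i+2}, a_i)$ if $i$ is even. The next lemma shows that two paths suffice to occupy all $N$ tracks.

\begin{lemma}
\label{lem:spiral}
Let $P_1$ and $P_2$ be disjoint paths of $R^+$, where $P_1$ goes from $a_1$ to $b_{N-1}$ and $P_2$ goes from $a_N$ to $b_2$. Then $P_1 \cup P_2$ contains disjoint traverses $Q_1, \ldots, Q_N$ such that $Q_i$ goes from $a_i$ to $b_i$ and takes, in each column of track $i$, one of the two routes of that track.
\end{lemma}
\begin{proof}
Deleting the return edges splits $P_1$ and $P_2$ into disjoint traverses, each from some $a_i$ to some $b_{i'}$. Every $a_i$ on $P_1 \cup P_2$ starts one of them, and every $b_i$ on $P_1 \cup P_2$ ends one of them. By Proposition~\ref{prop:order}, we may list them from bottom to top as $Q_1, Q_2, \ldots$. Along this list, the indices of the first vertices increase, and so do those of the last vertices.

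We show by induction on $i \in [N]$ that $Q_i$ exists, goes from $a_i$ to $b_i$, and lies in $P_1$ for odd $i$ and in $P_2$ for even $i$. Assume this for all indices smaller than $i$. Then all the remaining traverses start and end at indices at least $i$.

Suppose $i$ is odd, so that $i + 1 \leq N$. We claim that $a_i \in P_1$ and $b_{i+1} \in P_2$. This is clear for $i = 1$. For $i \geq 3$, the path $P_1$ contains $b_{i-2}$ and does not end there, and the only edge leaving $b_{i-2}$ goes to $a_i$. Similarly, $P_2$ contains $a_{i-1}$ and does not start there, and the only edge entering $a_{i-1}$ comes from $b_{i+1}$. This proves the claim. Hence $Q_i$ exists, starts at $a_i$, and lies in $P_1$. Being the lowest remaining traverse, it ends at $b_i$ or $b_{i+1}$. Since $b_{i+1} \in P_2$, it ends at $b_i$.

Suppose $i$ is even. The previous step showed that $b_i \in P_2$. Hence $Q_i$ exists, ends at $b_i$, and lies in $P_2$. If $i = N$, then it starts at $a_N$. Otherwise $P_1$ continues from $b_{i-1}$ to $a_{i+1}$. Then $Q_i$, the lowest remaining traverse, starts at $a_i$ or $a_{i+1}$, and since $a_{i+1} \in P_1$ it starts at $a_i$. This completes the induction.

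Now fix an integer $z$. The vertices of $R$ with abscissa $z$ are the $u_{i,z}$ with $i \in [N]$ and $i \leq z \leq i + n + 1$. For exactly these values of $i$, the traverse $Q_i$ has a vertex with abscissa $z$. As the traverses are ordered from bottom to top, that vertex is $u_{i,z}$. The only paths of $R$ from $u_{i,z}$ to $u_{i,z+1}$ are the two routes, so the lemma follows.
\qed
\end{proof}

We next encode the formula. Let $G_0$ be obtained from $R^+$ by adding vertices $o_0, \ldots, o_M$, the edge $(o_M, a_N)$, and the following edges, some of which are parallel. For each $i \in [N]$, let $j = \lceil i/n \rceil$. If $x(i)$ occurs in $C_j$, we add an edge $\gamma_i$ from $o_{j-1}$ to $o_j$. We also designate one or two pairs of edges as the {\em conflicts of index $i$}:
\begin{enumerate}
\item $\{\alpha_i, \beta_i\}$, always;
\item $\{\gamma_i, \beta_i\}$, if $x(i)$ occurs positively in $C_j$;
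\item $\{\gamma_i, \alpha_i\}$, if $x(i)$ occurs negatively in $C_j$.
\end{enumerate}
A {\em solution} of $G_0$ is a pair of disjoint paths, one from $a_1$ to $b_{N-1}$ and one from $o_0$ to $b_2$, which together use at most one edge of each conflict.

\begin{lemma}
\label{lem:conflict}
$G_0$ has a solution if and only if $\varphi$ is satisfiable.
\end{lemma}
\begin{proof}
Suppose a satisfying assignment is given. Let $Q_i$ be the path from $a_i$ to $b_i$ that takes, in each column $z$ of track $i$, the upper route if $x(z)$ is true and the lower route otherwise. All tracks make the same choice in a given column, so these paths are disjoint. The return edges join the $Q_i$ with odd $i$ into a path from $a_1$ to $b_{N-1}$, and those with even $i$ into a path from $a_N$ to $b_2$. We precede the latter by a path through $o_0, \ldots, o_M$ that uses, for each clause, the edge $\gamma_i$ of a true literal. Since $x(i) = x(i+n)$, the edge $\alpha_i$ is used exactly when $x(i)$ is true, and $\beta_i$ is used exactly when $x(i)$ is false. Hence no conflict has both of its edges used.

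Conversely, suppose a solution is given. Its second path begins with $o_0, \ldots, o_M, a_N$, and everything else lies in $R^+$. Let $Q_1, \ldots, Q_N$ be as in Lemma~\ref{lem:spiral}. For $i \in [N]$, let $y_i = 1$ if $Q_i$ takes the upper route in column $i$, and $y_i = 0$ otherwise. Define $y'_i$ in the same way for column $i + n$. Thus $y_i = 1$ means that $Q_i$ uses $\alpha_i$, and $y'_i = 0$ means that it uses $\beta_i$. The conflict $\{\alpha_i, \beta_i\}$ gives $y_i \leq y'_i$.

We also have $y'_i \leq y_{i+n}$ whenever $i + n \leq N$. Indeed, column $i + n$ is common to the tracks $i, \ldots, i+n$. If $Q_i$ takes its upper route there, then it blocks the lower route of track $i+1$. So $Q_{i+1}$ takes its upper route as well, and so on up to $Q_{i+n}$.

Therefore, for each $i \in [n]$, the $0/1$ sequence
\[
y_i,\ y'_i,\ y_{i+n},\ y'_{i+n},\ y_{i+2n},\ y'_{i+2n},\ \ldots
\]
is non-decreasing. The copies of $\varphi$ divide it into $n+1$ consecutive segments, and it is constant on all but at most one of them. As there are $n$ sequences, there is a copy on which all of them are constant. Assign to $x_i$ the value of the $i$th sequence on this copy. For each clause of this copy, the solution uses one of its edges $\gamma_i$. If the corresponding literal is positive, then $\beta_i$ is unused and $y'_i = 1$. If it is negative, then $\alpha_i$ is unused and $y_i = 0$. In both cases the literal is true, so $\varphi$ is satisfied.
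\qed
\end{proof}

It remains to enforce the conflicts. We use the switch of \cite{FHW80} in a condensed form, and include its short analysis. List the conflicts as $\{e_k^0, e_k^1\}$, $k \in [J]$, in order of {\em non-increasing} index. The digraph $G_\varphi$ is obtained from $G_0$ in three steps.
\begin{enumerate}
\item For each $k \in [J]$ and $\eps \in \{0, 1\}$, subdivide $e_k^\eps$ by two new consecutive vertices $q_k^\eps \to r_k^\eps$. An edge that belongs to two conflicts receives its two pairs one after the other.
\item Add vertices $f_0, \ldots, f_J$ and $g_0, \ldots, g_J$, and vertices $p_k^0, p_k^1$ for $k \in [J]$. For each $k$ and $\eps$, add the edges of the paths
\[
F_k^\eps:\ f_{k-1} \to p_k^\eps \to q_k^\eps \to f_k
\qquad\mbox{and}\qquad
B_k^\eps:\ g_k \to r_k^\eps \to p_k^{1-\eps} \to g_{k-1}.
\]
\item Add the edges $(f_J, a_1)$ and $(b_2, g_J)$.
\end{enumerate}
The eight vertices $p_k^0, p_k^1, q_k^0, q_k^1, r_k^0, r_k^1, f_k, g_k$ form the {\em switch} of the $k$th conflict. The terminals are
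\[
s_1 = f_0, \qquad t_1 = b_{N-1}, \qquad s_2 = o_0, \qquad t_2 = g_0.
\]
No edge enters $s_1$ or $s_2$, and no edge leaves $t_1$ or $t_2$. Every $\gamma_i$ has been subdivided, so no parallel edges remain. The construction takes polynomial time.

\begin{lemma}
\label{lem:equiv}
$G_\varphi$ is a yes-instance if and only if $\varphi$ is satisfiable.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:conflict}, it suffices to show that $G_\varphi$ is a yes-instance if and only if $G_0$ has a solution.

Given a solution of $G_0$, choose $\eps_k$ for each $k$ so that $e_k^{\eps_k}$ is unused. Precede the first path by $F_1^{\eps_1}, \ldots, F_J^{\eps_J}$ and $(f_J, a_1)$. Continue the second path by $(b_2, g_J)$ and $B_J^{\eps_J}, \ldots, B_1^{\eps_1}$. This gives the required disjoint paths in $G_\varphi$.

Conversely, let $P_1$ and $P_2$ be disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$. Suppose that $f_{k-1} \in P_1$ and $g_{k-1} \in P_2$, as is the case for $k = 1$. We follow $P_1$ forwards and $P_2$ backwards. The successor of $f_{k-1}$ is $p_k^\eps$ for some $\eps$, so the predecessor of $g_{k-1}$ is $p_k^{1-\eps}$. The next four steps are then forced.
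\begin{itemize}
\item The out-neighbors of $p_k^\eps$ are $g_{k-1}$ and $q_k^\eps$, so $P_1$ goes on to $q_k^\eps$.
\item The in-neighbors of $p_k^{1-\eps}$ are $f_{k-1}$ and $r_k^\eps$, so $P_2$ comes from $r_k^\eps$.
\item The out-neighbors of $q_k^\eps$ are $r_k^\eps$ and $f_k$, so $P_1$ goes on to $f_k$.
\item The in-neighbors of $r_k^\eps$ are $q_k^\eps$ and $g_k$, so $P_2$ comes from $g_k$.
\end{itemize}
By induction, there are $\eps_1, \ldots, \eps_J$ such that $P_1$ begins with $F_1^{\eps_1}, \ldots, F_J^{\eps_J}$ and $P_2$ ends with $B_J^{\eps_J}, \ldots, B_1^{\eps_1}$. These parts contain all the vertices $f_k$, $g_k$, $p_k^0$, and $p_k^1$. The rest of $P_1$, which starts at $a_1$, and the rest of $P_2$, which ends at $b_2$, therefore lie in the subdivision of $G_0$. They avoid $q_k^{\eps_k}$, and hence the edge $e_k^{\eps_k}$, for every $k$. So they form a solution of $G_0$.
\qed
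\end{proof}

\section{Few strong sets pass a level: proofs of Theorems~\ref{thm:paths} and~\ref{thm:gap}}
\label{sec:ply}
We first isolate the one property of minors that we need.

\begin{definition}
A {\em lifting} of a digraph $H$ into a digraph $G$ is a map $\mu$ from the strong sets of $H$ to the strong sets of $G$ such that
\begin{enumerate}
\item $S \subseteq S'$ implies $\mu(S) \subseteq \mu(S')$, and
\item $S \cap S' = \emptyset$ implies $\mu(S) \cap \mu(S') = \emptyset$.
\end{enumerate}
\end{definition}

A composition of liftings is a lifting, and a lifting maps every asteroidal triple to an asteroidal triple.

\begin{lemma}
\label{lem:lift}
If $H$ is a minor of $G$, then there is a lifting of $H$ into $G$.
\end{lemma}
\begin{proof}
By composition, we may assume that $H$ is obtained by a single deletion or contraction. For $v \in V(H)$, let $U_v$ be the set of vertices of $G$ that become $v$. For each edge $e$ of $H$, choose an edge $\hat{e}$ of $G$ that becomes $e$. The sets $U_v$ are disjoint and have the following property.
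\begin{quote}
$(*)$ If $e$ enters $v$ and $e'$ leaves $v$, then $G[U_v]$ contains a path from the head of $\hat{e}$ to the tail of $\hat{e}'$.
\end{quote}
This is clear if $U_v$ is a single vertex or a strong set. If $U_v$ consists of the ends of a contracted edge $(a, b)$, it can fail only when $\hat{e}$ enters $b$ and $\hat{e}'$ leaves $a$. But then $(a, b)$ is not butterfly contractible.

Let $S$ be a strong set of $H$, and take a closed walk in $H[S]$ through all edges of $H[S]$. By $(*)$, it yields a closed walk in $G[\bigcup_{v \in S} U_v]$ through all the corresponding edges $\hat{e}$. Let $\mu(S)$ be the vertex set of the strongly connected component of $G[\bigcup_{v \in S} U_v]$ that contains these edges. This map preserves inclusion and disjointness.
\qed
\end{proof}

\begin{remark}
The directed minor models of Kreutzer and Tazari \cite{KT12} satisfy $(*)$ by definition, so they also give liftings. The semi-strong minors of Chudnovsky and Seymour \cite{CS26} are minors in our sense. Both relations include topological minors, so our proofs give Theorems~\ref{thm:paths}--\ref{thm:npc} for them as well.
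\end{remark}

A path-decomposition of an undirected graph assigns an interval to each connected vertex set, so that few disjoint sets share a point. We retain this property, for strong sets only.

\begin{definition}
A {\em layout} of a digraph $G$ assigns to each strong set $S$ a non-empty interval $I(S)$ of integers, such that $S \subseteq S'$ implies $I(S) \subseteq I(S')$. Its {\em ply} is the maximum number of pairwise disjoint strong sets whose intervals have a common point. We denote by $\ply(G)$ the minimum ply of a layout of $G$.
\end{definition}

\begin{proposition}
\label{prop:monotone}
If there is a lifting of $H$ into $G$, then $\ply(H) \leq \ply(G)$.
\end{proposition}
\begin{proof}
If $\mu$ is the lifting and $I$ is a layout of $G$, then $S \mapsto I(\mu(S))$ is a layout of $H$ of no larger ply.
\qed
\end{proof}

The bound for trees in the next lemma is the classical three-branch argument of Parsons \cite{Par78}.

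\begin{lemma}
\label{lem:lower}
For every $d \geq 1$, we have $\ply(K_{4d-2}) \geq d$ and $\ply(T_d) \geq d$.
\end{lemma}
\begin{proof}
Let $I$ be a layout of $K_{4d-2}$. Partition the vertices into pairs $S_1, \ldots, S_{2d-1}$ and choose $\ell_i \in I(S_i)$. We may assume that $\ell_1 \leq \cdots \leq \ell_{2d-1}$. Then $S_d$ and the sets $S_i \cup S_{2d-i}$ for $i < d$ are $d$ disjoint strong sets whose intervals contain $\ell_d$.

For $T_d$ we use induction. We have $\ply(T_1) \geq 1$, since $T_1$ has a strong set. Let $I$ be a layout of $T_{d+1}$, and let $S_1, S_2, S_3$ be the vertex sets of the three copies of $T_d$ below the root. Each $S_i$ contains $d$ disjoint strong sets whose intervals share a point $\ell_i$. We may assume that $\ell_1 \leq \ell_2 \leq \ell_3$. The root together with $S_1 \cup S_3$ is a strong set disjoint from $S_2$. Its interval contains $\ell_1$ and $\ell_3$, and hence $\ell_2$. This gives $d + 1$ disjoint strong sets at $\ell_2$.
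\qed
\end{proof}

\begin{lemma}
\label{lem:upper}
For every formula $\varphi$, we have $\ply(G_\varphi) \leq 24$.
\end{lemma}
\begin{proof}
The edges of $R$ other than the $\alpha_i$ and $\beta_i$ are edges of $G_\varphi$. We call them {\em grid edges}, and we call all other edges of $G_\varphi$ {\em seam edges}. Let $Z$ consist of the entries, the exits, and all vertices outside $R$. Both ends of every seam edge are in $Z$. No grid edge enters an entry or leaves an exit. Hence a walk between two consecutive visits to $Z$ is either a single seam edge or a traverse.

We give each vertex of $Z$ a {\em level}. For $i \in [N]$, level $i$ is given to $a_i, a'_i, b_i, b'_i$ and to the vertices of the one or two switches whose conflicts have index $i$. These are at most $4 + 16 = 20$ vertices. In addition, $o_j$ has level $jn$, and $f_0$ and $g_0$ have level $N + 1$.

Since $R$ is acyclic, every strong set $S$ meets $Z$. Let $I(S)$ be the smallest interval that contains the levels of the vertices of $S \cap Z$. This is a layout. The terminals $o_0$, $f_0$, and $g_0$ lie in no strong set, so all intervals are contained in $[N]$.

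Fix $\ell \in [N]$ and let $j = \lceil \ell/n \rceil$. We say that a seam edge or a traverse {\em skips} $\ell$ if one of its ends has level smaller than $\ell$ and the other has level larger than $\ell$. Every index has a conflict, and the conflicts are listed in order of index. So consecutive switches differ in level by at most 1, the first switch has level $N$, and the last has level 1. The subdivided edges $\alpha_i$ and $\beta_i$ stay in level $i$. The edges $(f_J, a_1)$, $(b_2, g_J)$, and $(o_M, a_N)$ change the level by at most 1. Thus a seam edge that skips $\ell$ is of one of two kinds:
\begin{itemize}
\item the return edge between levels $\ell - 1$ and $\ell + 1$, if there is one;
\item the first or last edge of a subdivided $\gamma_i$ with $\lceil i/n \rceil = j$, which is incident with $o_{j-1}$ or $o_j$.
\end{itemize}
Let $X$ consist of the vertices of level $\ell$, the vertices $o_{j-1}$ and $o_j$, and one end of that return edge. Then $|X| \leq 20 + 2 + 1 = 23$, and every seam edge that skips $\ell$ has an end in $X$.

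Let $S$ be a strong set with $\ell \in I(S)$ and $S \cap X = \emptyset$. It has a vertex of level smaller than $\ell$, a vertex of level larger than $\ell$, and none of level $\ell$. Take a closed walk in $G_\varphi[S]$ through these two vertices, and cut it at its visits to $Z$. Some piece skips $\ell$ upwards and some piece skips $\ell$ downwards. Neither is a seam edge, so both are traverses.

Suppose $S$ and $S'$ are two disjoint strong sets of this kind. Let $Q$ be a traverse in $S$ that skips $\ell$ upwards, and let $Q'$ be a traverse in $S'$ that skips $\ell$ downwards. The entries of level $i$ are drawn at heights $i$ and $i + \frac12$, and the exits of level $i$ at heights $i - \frac12$ and $i$. So $Q$ starts lower than $Q'$ and ends higher than $Q'$, contradicting Proposition~\ref{prop:order}.

Hence, among disjoint strong sets whose intervals contain $\ell$, at most 23 meet $X$ and at most one avoids $X$.
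\qed
\end{proof}

We can now prove Theorem~\ref{thm:paths}. By Lemma~\ref{lem:lower}, both $K_{98}$ and $T_{25}$ have ply at least 25. By Proposition~\ref{prop:monotone} and Lemma~\ref{lem:upper}, neither has a lifting into $G_\varphi$. So neither is a minor of $G_\varphi$, by Lemma~\ref{lem:lift}. The problem is in NP, and Lemma~\ref{lem:equiv} gives its hardness.

To prove Theorem~\ref{thm:gap}, let $D$ be the digraph that Theorem~\ref{thm:cylinder} provides for $G_\varphi$ and $k = 2t(t-1)$.

Suppose $\varphi$ is satisfiable. Then $D$ contains a subdivision of $K_k$, so $K_t$ is a topological minor and a butterfly minor of $D$. To obtain a strong minor, match the $t(t-1)$ edges $(v_{2i-1}, v_{2i})$ of $D$ with the ordered pairs $(c, c')$ of distinct colors in $[t]$. Give the tail of each such edge the color $c$ and its head the color $c'$. The vertices of one color, together with the subdivided edges between them, form a strong set. These $t$ strong sets are disjoint. Contracting them and deleting all other vertices gives $K_t$.

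Suppose $\varphi$ is unsatisfiable, and let $H$ be $K_{294}$ or $T_{26}$. Then $H$ has an asteroidal triple $S_1, S_2, S_3$ whose members induce copies of $K_{98}$ or of $T_{25}$, respectively. If $H$ were a minor of $D$, there would be a lifting $\mu$ of $H$ into $D$, and $\mu(S_1), \mu(S_2), \mu(S_3)$ would be an asteroidal triple of $D$. By Theorem~\ref{thm:cylinder}, some $\mu(S_i)$ would lie in a copy of $G_\varphi$. The restriction of $\mu$ to the strong subsets of $S_i$ would then be a lifting of $K_{98}$ or $T_{25}$ into $G_\varphi$, and we have seen that there is none. Theorem~\ref{thm:gap} follows.

\section{Proof of Theorem~\ref{thm:cylinder}}
\label{sec:cylinder}
Let $G$ be an instance with terminals $s_1, t_1, s_2, t_2$, and let $k \geq 2$. We work on the cylinder obtained from $[0, 1] \times \mathbb{R}$ by identifying $(0, y)$ with $(1, y)$ for every $y$. Let $L$ be the line formed by the identified points.

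We first draw $K_k$. Place $v_i$ on $L$ at height $i$, and draw each edge $(v_i, v_{i+1})$ as a segment of $L$. Each of the other $(k-1)^2$ edges is drawn as a polygonal curve, called a {\em wire}, that goes once around the cylinder from left to right.

Between abscissas $\frac13$ and $\frac23$, the wires run in $(k-1)^2$ horizontal lanes. At abscissa $\frac13$ they are sorted from bottom to top by the heights of their tails, and at abscissa $\frac23$ by the heights of their heads. Straight segments join the tails to the left ends of the lanes and the right ends of the lanes to the heads. Because of the sorting, these segments do not cross. We transform the first order into the second by fewer than $k^4$ swaps of adjacent wires. For each swap we reserve a {\em box}, a closed rectangle whose horizontal sides lie on the two lanes concerned, and let the two wires exchange lanes along its diagonals. The boxes occupy disjoint ranges of abscissas inside $(\frac13, \frac23)$.

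The digraph $D$ is obtained by replacing the crossing in each box by a copy of $G$. We place $s_1$ at the lower left corner, $t_1$ at the upper right corner, $s_2$ at the upper left corner, and $t_2$ at the lower right corner. The other vertices of the copy are not drawn. The pieces of wires outside the boxes and the $k - 1$ segments of $L$ become edges of $D$, which we call {\em links}. Links enter a copy only at $s_1$ and $s_2$, and leave it only at $t_1$ and $t_2$. No link has both ends in the same copy, so the copies are induced. The digraph $D$ is determined by the sequence of swaps and can be constructed in polynomial time.

If $G$ is a yes-instance, we route the two wires through each copy along the two disjoint paths. This gives the subdivision required by the first property.

From now on, suppose that $G$ is a no-instance. Call a strong set of $D$ {\em global} if it is not contained in one copy of $G$. The {\em trace} $\tr(S)$ of a global strong set $S$ is the union of the following curves on the cylinder:
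\begin{enumerate}
\item the links with both ends in $S$;
\item for each box and all $i, j \in \{1, 2\}$ such that the copy of $G$ in this box has a path from $s_i$ to $t_j$ inside $S$, the straight segment from $s_i$ to $t_j$, which we call a {\em chord}.
\end{enumerate}
Clearly $S \subseteq S'$ implies $\tr(S) \subseteq \tr(S')$. We call a closed curve {\em essential} if its winding number around the cylinder is non-zero.

\begin{lemma}
\label{lem:essential}
The trace of a global strong set is connected and contains an essential simple closed curve.
\end{lemma}
\begin{proof}
Let $S$ be global. Then $D[S]$ contains a link. As $D[S]$ is strongly connected, it has a closed walk that contains all its links and, for each chord of $\tr(S)$, a path giving rise to that chord. Each maximal subwalk inside a copy of $G$ goes from some $s_i$ to some $t_j$. It contains no other terminal, since no edge of $G$ enters $s_1$ or $s_2$ or leaves $t_1$ or $t_2$. Replacing each of these subwalks by its chord, we obtain a closed polygonal curve whose image is $\tr(S)$. So $\tr(S)$ is connected.

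This curve never moves to the left. It cannot stay in $L$, because all links in $L$ point upwards. Its winding number is therefore positive. After subdivision at the crossing points, it is a closed walk in a finite graph embedded in the cylinder. Splitting it repeatedly at repeated vertices decomposes it into simple closed curves whose winding numbers have a positive sum. One of these is essential.
\qed
\end{proof}

\begin{lemma}
\label{lem:disjoint}
Disjoint global strong sets have disjoint traces.
\end{lemma}
\begin{proof}
Two distinct links meet only in a common end, and the same is true of a link and a chord. The ends of the links and chords of $\tr(S)$ belong to $S$. So the traces of disjoint sets can meet only in two chords of the same box. These chords come from two disjoint paths in a copy of $G$. As $G$ is a no-instance, the paths go from $s_1$ to $t_2$ and from $s_2$ to $t_1$. The chords are then the bottom and the top side of the box, which are disjoint.
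\qed
\end{proof}

Suppose, for a contradiction, that $D$ has an asteroidal triple $S_1, S_2, S_3$ of global strong sets. By Lemma~\ref{lem:essential}, we may choose an essential simple closed curve $\Gamma_i \subseteq \tr(S_i)$ for each $i$. By Lemma~\ref{lem:disjoint}, these curves are disjoint. If we view the cylinder as a punctured plane, then each $\Gamma_i$ bounds a disc containing the puncture, so the three discs are nested. After renumbering, $\Gamma_2$ separates $\Gamma_1$ from $\Gamma_3$.

Let $S$ be a strong set that contains $S_1 \cup S_3$ and is disjoint from $S_2$. It is global, and its trace is connected and contains $\Gamma_1$ and $\Gamma_3$. Hence $\tr(S)$ meets $\Gamma_2 \subseteq \tr(S_2)$, contradicting Lemma~\ref{lem:disjoint}. This establishes the second property, and with it Theorem~\ref{thm:cylinder}.

\end{document}
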